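# The order of the constant in the first selection lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large finite set in $\mathbb R^d$ has a point in at least a $(2e)^{-d}$ fraction of its simplices. Earlier lower bounds were of order $e^{-\Theta(d\log d)}$. Together with the upper bound of Bukh, Matoušek and Nivasch, this shows that the optimal constant is $e^{-\Theta(d)}$. We also prove Sierksma's conjecture up to a factor of 4 per point, give an exponential constant for colourful selection, and show that the optimal constant in Pach's selection theorem is $e^{-\Theta(d\log d)}$.

## 1. Previous work and results

Throughout, $d\ge1$, $D=d+1$, and simplices and cones are closed.

### The first selection lemma

Let $c_d$ be the largest constant such that, for any $n$ points in general position in $\mathbb R^d$, some point lies in at least $(c_d-o(1))\binom n{d+1}$ of the simplices they span.

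Boros and Füredi [6] proved $c_2\ge2/9$, and Bárány [2] proved $c_d\ge(d+1)^{-d}$. Gromov [13] improved this to
$$c_d\ge \frac{2d}{(d+1)\,(d+1)!}.$$
Matoušek and Wagner [22] and Král', Mach and Sereni [21] refined his method, but the known lower bounds remained of order $e^{-\Theta(d\log d)}$. Bukh, Matoušek and Nivasch [9] proved $c_d\le d!/(d+1)^d=e^{-\Theta(d)}$ and conjectured equality. Whether $c_d$ decays exponentially or faster has been open; see [22] and [3, §7.4] for the history. We settle this question.

**Theorem 1.** *We have $c_d\ge d!/(2d)^d>(2e)^{-d}$. Hence $c_d=e^{-\Theta(d)}$.*

*More generally, let $k\ge0$, and let $\mu_0,\dots,\mu_k$ be compactly supported probability measures on $\mathbb R^{d+k}$. There is an affine $k$-flat $F$ such that, for every $i$:*

*(a) for every $v$ not parallel to $F$, the convex hull of $d$ independent $\mu_i$-random points meets $F+\mathbb R_{\ge0}v$ with probability at least $d!/(2d)^d$;*

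*(b) the convex hull of $d+1$ such points meets $F$ with probability at least $d!/(2d)^d$.*

This bound exceeds Gromov's for all $d\ge7$.

### Tverberg partitions

Put $N=(r-1)D$. Let $\mathrm{Tv}(r,d)$ be the least possible number of unordered partitions of $N+1$ points in $\mathbb R^d$ into $r$ parts whose convex hulls have a common point. In 1979 Sierksma showed that $\mathrm{Tv}(r,d)\le((r-1)!)^d$ and conjectured equality.

Vućić and Živaljević [28] proved $\mathrm{Tv}(r,d)\ge(r/2)^{N/2}/(r-1)!$ for prime $r$. Hell [16] treated prime powers and proved the bound $(r-d)!$ for general $r\ge d$. Recently M. and P. Blagojević [5] obtained bounds exponential in $d$ for every $r\ge3$. In all these results the growth rate per dimension is at most $(r/2)^{(r-1)/2}$, roughly the square root of the conjectured rate.

**Theorem 2.** *For all $r\ge2$,*
$$\mathrm{Tv}(r,d)\ \ge\ \frac4{(r-1)!}\Big(\frac r8\Big)^{N}\ \ge\ 4^{-N}\,((r-1)!)^d .$$
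*In particular, $\log \mathrm{Tv}(r,d)=(1-O(1/\log r))\,d\log((r-1)!)$ as $r\to\infty$, uniformly in $d$.*

The new growth rate $(r/8)^{r-1}$ improves the previous ones for every $r\ge33$.

### Colourful selection and Pach's theorem

When the $D$ vertices are drawn from $D$ different measures, Karasev [19] proved a selection theorem with constant $1/D!$. Jiang [18] improved the constant to $2d/(D\cdot D!)$.

**Theorem 3.** *Let $X_1,\dots,X_D$ be independent bounded random points in $\mathbb R^d$. Some point lies in their convex hull with probability at least $\big(D!/(2D)^D\big)^2>30^{-D}$.*

Let $p_d$ be the largest constant with the following property. Any $n$-element sets $P_1,\dots,P_D\subset\mathbb R^d$ have subsets $Y_i\subseteq P_i$ of size at least $p_dn$ such that all simplices with one vertex in each $Y_i$ share a point. Pach [23] proved $p_d>0$. The best previous bounds were
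$$2^{-O(d^2\log d)}\le p_d\le e^{-(1/2-o(1))d\log d}.$$
The lower bound is due to Fox, Pach and Suk [12], and the upper bound to Karasev, Kynčl, Paták, Patáková and Tancer [20].

**Theorem 4.** *We have $p_d\ge(10D)^{-3D}$. Hence $p_d=e^{-\Theta(d\log d)}$.*

We do not prove the exact values conjectured by Bukh–Matoušek–Nivasch and by Sierksma.

### Method

Our starting point is the paper of Bárány and Karasev [4]. They regard the first moment of a weighted measure as a section of the canonical bundle over a Grassmannian, and use the Euler class to make it vanish. They also obtain Carathéodory-type theorems from a degree argument on joins.

We combine these ideas quantitatively. When the moment vanishes, a degree argument shows that a determinant-weighted count of cones is the same at all generic points. We choose the weights so that the vectors are also isotropic, and estimate this common value by a Gaussian integral. This gives Theorem 1 and, with Sarkaria's tensor construction, Theorem 2. Theorems 3 and 4 use the same normalization without topology.

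## 2. Preliminaries

We use the Alexandrov–Fenchel inequality [26, §7.3] and three other published results.

**Fact A** (radial isotropic position; Tyler [27], in the form of [10]; see also Forster [11]). *Let $Z$ be an almost surely nonzero random vector in $\mathbb R^m$. Suppose that $\mathbb P(Z\in W)<\dim W/m$ for every linear subspace $0\ne W\ne\mathbb R^m$. Then there is a symmetric positive definite $T$, unique up to a positive factor, such that $u=TZ/|TZ|$ satisfies $\mathbb E\,uu^{\mathsf T}=I/m$.*

**Fact B** (Euler class; see [4, Lemma 3.1]). *Any $k+1$ continuous sections of the canonical bundle over the Grassmannian of $d$-dimensional subspaces of $\mathbb R^{d+k+1}$ have a common zero.*

**Fact C** (Gurvits [14]). *Let $M_1,\dots,M_D$ be positive semidefinite $D\times D$ matrices of trace 1 with sum $I$. Then the coefficient of $x_1\cdots x_D$ in $\det(\sum x_iM_i)$ is at least $D!/D^D$.*

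Let $(u_j)_{j\in J}$ be a finite indexed family in $\mathbb R^m$. For an $m$-element set $B\subseteq J$, write
$$[B]=|\det(u_j:j\in B)|,\qquad C_B=\operatorname{cone}(u_j:j\in B).$$
If all $|u_j|\le1$, then $[B]\le1$ by Hadamard's inequality. Call $y$ *generic* if it is not in the linear span of fewer than $m$ of the vectors.

**Lemma 5.** *Suppose $|u_j|\le1$ and $w_j>0$ for all $j$. Put $w^B=\prod_{j\in B}w_j$ and $M=\sum w_ju_ju_j^{\mathsf T}$. Then some generic $y$ satisfies*
$$\sum_{B:\ y\in C_B}w^B[B]\ \ge\ 2^{-m}\det M .$$

*Proof.* Assume $\det M>0$. Let $\theta_j$ be the absolute values of independent standard normal variables, and put $c=\mathbb E\theta_j$. Let $g$ be Gaussian with mean $z$ and covariance $I$. A change of variables gives, for each fixed $B$,
$$\mathbb P(g\in C_B)=2^{-m}[B]\ \mathbb E_\theta\exp\Big(\tfrac12\sum_{j\in B}\theta_j^2-\tfrac12\Big|\sum_{j\in B}\theta_ju_j-z\Big|^2\Big).\tag{1}$$

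Now choose $B$ at random, independently of $\theta$, with probability $w^B[B]^2/\det M$. These probabilities sum to 1 by Cauchy–Binet. Put $f_j=\sqrt{w_j}\,M^{-1/2}u_j$ and $K_{ij}=\langle f_i,f_j\rangle$. Cauchy–Binet also gives $\mathbb E\prod_{j\in B}(1+s_j)=\det(I+\sum s_jf_jf_j^{\mathsf T})$. Comparing coefficients yields the standard formulas
$$\mathbb P(j\in B)=K_{jj},\qquad \mathbb P(i,j\in B)=K_{ii}K_{jj}-K_{ij}^2\quad(i\ne j).\tag{2}$$

Let $Y=\sum_{j\in B}\theta_ju_j$, and take $z=\mathbb EY=c\sum K_{jj}u_j$. By (2),
$$\mathbb E|Y-z|^2=\sum_jK_{jj}|u_j|^2-c^2\sum_{i,j}K_{ij}^2\langle u_i,u_j\rangle\le m,$$
because $\sum K_{jj}=m$ and the last sum equals $|\sum_jf_j\otimes f_j\otimes u_j|^2$.

Since $\mathbb E\sum_{j\in B}\theta_j^2=m$, formula (1) and Jensen's inequality give
$$\sum_Bw^B[B]\,\mathbb P(g\in C_B)=2^{-m}\det M\cdot\mathbb E\exp\Big(\tfrac12\sum_{j\in B}\theta_j^2-\tfrac12|Y-z|^2\Big)\ge2^{-m}\det M.$$
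The vector $g$ is almost surely generic, so the lemma follows. ∎

A *balanced system* is a family as above with a partition into nonempty classes $J=J_1\sqcup\dots\sqcup J_s$ such that $\sum_{j\in J_i}u_j=0$ for every $i$. The *type* of $B$ is $(|B\cap J_i|)_{i\le s}$.

**Lemma 6.** *For a balanced system and a type $\alpha$, the number*
$$G_\alpha=\sum_{B\text{ of type }\alpha,\ y\in C_B}[B]$$
*does not depend on the generic point $y$.*

This is the balancing argument familiar from tropical geometry. For classes of three vectors, the invariant and its interpretation as a mixed volume are also used in Hajiaghayi's recent algorithm for Tverberg partitions [15].

*Proof.* We may assume that the vectors span $\mathbb R^m$, as otherwise the sum is zero. Join two generic points by a path that crosses the hyperplanes spanned by the vectors transversally and one at a time. Choose it to avoid all spans of at most $m-2$ vectors.

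Consider a crossing point $y_0$ in a hyperplane $H$. The cones entered or left are the cones $C_{F\cup\{j\}}$ such that $F$ indexes a basis of $H$, the point $y_0$ lies in the relative interior of the cone of this basis, and $u_j\notin H$. Such a cone is entered or left according to the side of $H$ containing $u_j$.

For fixed $F$, the type $\alpha$ either allows no $j$ or determines the class $J_i$ containing $j$. In the latter case the net change is
$$\pm\sum_{j\in J_i}\det(u_F,u_j)=0.\qquad∎$$

## 3. Proof of Theorem 1

**Proposition 7.** *Let $u$ be a random unit vector in $\mathbb R^d$ with $\mathbb Eu=0$ and $\mathbb E\,uu^{\mathsf T}=I/d$. Let $u^{(1)},\dots,u^{(d)}$ be independent copies. Then, for every $y$,*
$$\mathbb P\big(y\in\operatorname{cone}(u^{(1)},\dots,u^{(d)})\big)\ge d!/(2d)^d.$$

*Proof.* For $v_1,\dots,v_d$ in the unit ball, put
$$\varphi(y;v_1,\dots,v_d)=|\det(v_1,\dots,v_d)|\cdot\mathbf 1\{y\in\operatorname{cone}(v_1,\dots,v_d)\}.$$
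This function is at most 1. It is jointly upper semicontinuous, because it is continuous where the determinant vanishes and membership is a closed condition elsewhere.

Suppose first that $v$ has mean zero and takes finitely many values $u_j$ in the unit ball, with probabilities $w_j$. The vectors $w_ju_j$ form a balanced system with one class. By Lemmas 5 and 6, every generic $y'$ satisfies
$$\mathbb E\,\varphi(y';v^{(1)},\dots,v^{(d)})=d!\sum_{B:\ y'\in C_B}w^B[B]\ge d!\,2^{-d}\det\mathbb E\,vv^{\mathsf T}.$$

Apply this to the conditional expectations $v$ of $u$ on finite partitions of the sphere with mesh tending to zero, and to generic points $y'\to y$. Then $v\to u$ uniformly. The reverse Fatou lemma gives $\mathbb E\,\varphi(y;u^{(1)},\dots,u^{(d)})\ge d!/(2d)^d$, which proves the claim. ∎

**Proof of Theorem 1.** Part (a) implies (b). Indeed, condition on one of the $d+1$ points. If it lies in $F$, there is nothing to prove. Otherwise apply (a) to the half-flat opposite to that point.

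For (a), assume first that the measures are absolutely continuous. Let $X\sim\mu_i$ and $\hat X=(X,1)\in\mathbb R^{d+k+1}$. For a $d$-dimensional subspace $L$, let $\pi_L$ be the orthogonal projection onto $L$. The vector $\pi_L\hat X$ lies in any given proper subspace of $L$ with probability zero.

Fact A therefore gives a unique normalizing operator $T_i(L)$ on $L$ of norm 1. Extend it by zero on $L^\perp$, and define
$$u_i(L)=\frac{T_i(L)\hat X}{|T_i(L)\hat X|},\qquad m_i(L)=\mathbb E\,u_i(L)\in L .$$

*The moment $m_i$ is a continuous section.* Let $L_n\to L$. Any subsequence has a further subsequence along which $T_i(L_n)$ converges to an operator $T$. This operator is positive semidefinite, has norm 1 and vanishes on $L^\perp$. Almost surely $T\hat X\neq0$, so along this subsequence $u_i(L_n)\to T\hat X/|T\hat X|$. By bounded convergence the limit has second moment matrix $\pi_L/d$. Thus $T$ is nonsingular on $L$, and uniqueness gives $T=T_i(L)$. It follows that $m_i(L_n)\to m_i(L)$.

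*Construction of the flat.* By Fact B, choose $L$ with $m_0(L)=\dots=m_k(L)=0$, and write $T_i=T_i(L)$. Applying the inverse of $T_i$ on $L$ gives
$$\mathbb E\big[\pi_L\hat X/|T_i\hat X|\big]=0.$$
The last coordinate vector $e$ is not in $L$, since otherwise $\langle\pi_L\hat X,e\rangle=1$, contradicting this identity. Hence $F=\{x:(x,1)\in L^\perp\}$ is a $k$-flat.

If $v$ is not parallel to $F$, then $y=\pi_L(v,0)\neq0$. The half-flat $F+\mathbb R_{\ge0}v$ is the preimage of $\mathbb R_{\ge0}y$ under $x\mapsto\pi_L(x,1)$. If $T_iy$ lies in the cone of $d$ samples of $u_i(L)$, then the convex hull of the corresponding samples of $X$ meets this half-flat. Proposition 7 now gives (a).

*General measures.* Add an independent uniform error from the $\varepsilon$-ball to each random point. By (b), the resulting flats $F_\varepsilon$ meet a fixed compact set for $\varepsilon\le1$. So they converge to a flat $F$ along a sequence $\varepsilon\to0$.

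If a simplex misses $F+\mathbb R_{\ge0}v$, its perturbation misses $F_\varepsilon+\mathbb R_{\ge0}v$ for all small $\varepsilon$ in this sequence. The reverse Fatou lemma gives (a) for $F$.

Finally, apply (b) with $k=0$ to the uniform measure on $n$ points. A vertex is repeated with probability $O_d(1/n)$, so $c_d\ge d!/(2d)^d$. ∎

### Normalized lifts

Below, we apply Fact A to $(X,1)\in\mathbb R^D$, where $X$ is either absolutely continuous or uniform on more than $D$ points in general position. Its hypothesis holds in both cases. We call
$$a(p)=T(p,1)/|T(p,1)|$$
the *normalized lift* of $p$. If a nonzero $y$ lies in $\operatorname{cone}(a(p_1),\dots,a(p_s))$, then $T^{-1}y$ is a positive multiple of $(x,1)$ with $x\in\operatorname{conv}(p_1,\dots,p_s)$. The point $x$ depends only on $y$.

**Remark.** The normalized lifts of $n>D$ points in general position satisfy $\sum aa^{\mathsf T}=(n/D)I$. Lemma 5 then gives a point in at least $(n/(2D))^D$ simplices, with no error term. Since $\binom nD\le(en/D)^D$, the greedy argument of [1] yields weak $\varepsilon$-nets of size at most $(2e/\varepsilon)^D$ for such sets.

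## 4. Proof of Theorem 2

**Lemma 8.** *Fix a balanced system and $\alpha_3,\dots,\alpha_s$, and put $l=m-\sum_{i\ge3}\alpha_i$. The sequence $g_j=G_{(l-j,\,j,\,\alpha_3,\dots,\alpha_s)}$, $0\le j\le l$, is log-concave and has no internal zeros.*

*Proof.* We may assume that the vectors span $\mathbb R^m$. Put $\kappa_i=|J_i|-1$ and $q=\sum\kappa_i-m$. Each class is linearly dependent, so $G_\alpha=0$ unless $\alpha_i\le\kappa_i$ for all $i$. We identify the remaining numbers with mixed volumes.

Define
$$H=\Big\{z\in\mathbb R^J:\sum_{j\in J_i}z_j=0\text{ for all }i\Big\},\qquad R=\{(\langle u_j,w\rangle)_{j\in J}:w\in\mathbb R^m\}.$$
Since the system is balanced, $R\subseteq H$, and $\dim H/R=q$. Let $\pi:\mathbb R^J\to\mathbb R^J/R$ be the quotient map. Put $\Delta_i=\operatorname{conv}(e_j:j\in J_i)$ and $Q=\sum t_i\Delta_i$, where $t_i>0$.

Normalize volume on $H$ and on the faces of $Q$ by the integer lattices parallel to them. Give $H/R$ the quotient measure with respect to Lebesgue measure in $w$.

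Fix a generic $y$. The fibre of $\pi|_Q$ through $z$ is identified with the polytope
$$\{w: z_j+\langle u_j,w\rangle\ge0\text{ for all }j\}.$$
Faces of $Q$ with more than $m$ zero coordinates have dimension less than $q$. So in almost every fibre each vertex has exactly $m$ tight constraints.

By linear programming duality, a vertex with tight set $B$ minimizes $\langle y,w\rangle$ if and only if $y\in C_B$. The minimizer is unique because $y$ is generic. Hence the projections of the faces
$$F_B=\{z\in Q:z_j=0\text{ for }j\in B\},\qquad y\in C_B,$$
tile $\pi Q$ up to measure zero.

If such a $B$ has type $\alpha$, then $F_B$ is a product of simplices, of volume $\prod_i t_i^{\kappa_i-\alpha_i}/(\kappa_i-\alpha_i)!$. Projection multiplies this volume by $[B]$. To see this, omit one coordinate from each $J_i\setminus B$. The remaining coordinates are lattice coordinates on $H$. In them, the map $(w,z)\mapsto(\langle u_j,w\rangle)_j+z$, with $z$ parallel to $F_B$, is block triangular with determinant $\pm[B]$.

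Therefore
$$\operatorname{vol}\Big(\sum_i t_i\,\pi\Delta_i\Big)=\sum_{\alpha\le\kappa} G_\alpha\prod_i\frac{t_i^{\kappa_i-\alpha_i}}{(\kappa_i-\alpha_i)!}.$$
So $G_\alpha$ is $q!$ times the mixed volume in which $\pi\Delta_i$ occurs $\kappa_i-\alpha_i$ times.

For bodies with interior, the Alexandrov–Fenchel inequality makes the corresponding sequence positive and log-concave. A limit of such sequences is log-concave without internal zeros, so approximation finishes the proof. ∎

The next proposition counts solutions of the conic colourful Carathéodory theorem. Its induction is Gurvits's capacity method, in the form used by Brändén, Leake and Pak [7].

**Proposition 9.** *Let $U_1,\dots,U_m$ be families of $r$ unit vectors in $\mathbb R^m$, each with sum zero. Suppose that $\sum_i\sum_{u\in U_i}uu^{\mathsf T}=rI$. Then every point lies in at least $4(r/8)^m$ of the $r^m$ cones generated by one vector from each family.*

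*Proof.* Let $P(x)=\sum_\alpha G_\alpha x^\alpha$. For positive $x_1,\dots,x_m$, give the vectors of $U_i$ weight $x_i$. Lemmas 5 and 6 and Cauchy–Binet give
$$P(x)\ge2^{-m}\sum_B[B]^2w^B.$$
By (2) with unit weights, the distribution $[B]^2/r^m$ includes each vector with probability $1/r$. The weighted AM–GM inequality therefore gives
$$P(x)\ge(r/2)^m x_1\cdots x_m.\tag{3}$$

Let $P_l(x_1,\dots,x_l)$ be the coefficient of $x_{l+1}\cdots x_m$ in $P$. We claim that, for $l\ge2$ and positive variables,
$$P_l\ge c\,x_1\cdots x_l\quad\Longrightarrow\quad P_{l-1}\ge(c/4)\,x_1\cdots x_{l-1}.\tag{4}$$

Fix $x_1,\dots,x_{l-1}$ and write $P_l=\sum_j g_jx_l^j$, so that $g_1=P_{l-1}$. Merge $x_1U_1,\dots,x_{l-1}U_{l-1}$ into one class. Lemma 8, applied to this class and $U_l,\dots,U_m$, shows that $(g_j)$ is log-concave without internal zeros. We claim that
$$\inf_{t>0}\ t^{-1}\sum_jg_jt^j\le4g_1 .$$
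If $g_0=0$, let $t\to0$. Otherwise $g_j\le g_0(g_1/g_0)^j$ for all $j$. Then take $t=g_0/(2g_1)$ if $g_1>0$, and let $t\to\infty$ if $g_1=0$. This proves the inequality, and hence (4).

From (3) and (4) we get $G_{(1,\dots,1)}\ge4^{-(m-1)}(r/2)^m=4(r/8)^m$. Each determinant is at most 1, so the proposition holds at generic points. It holds everywhere because there are finitely many cones and they are closed. ∎

**Proof of Theorem 2.** For $r=2$, Radon's theorem suffices. Let $r\ge3$, and let the points be $p_0,\dots,p_N$. Being a Tverberg partition is a closed condition, so we may assume general position.

Put $a_i=a(p_i)$, with $T$ chosen for the uniform measure on $p_1,\dots,p_N$. Then $\sum_{i=1}^Na_ia_i^{\mathsf T}=(r-1)I$.

Following Sarkaria [25], let $v_1,\dots,v_r\in\mathbb R^{r-1}$ be the unit vertices of a regular simplex centred at 0. We have $\sum v_jv_j^{\mathsf T}=\frac r{r-1}I$. Hence the families
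$$U_i=\{v_j\otimes a_i:1\le j\le r\}\subset\mathbb R^N,\qquad1\le i\le N,$$
satisfy the hypotheses of Proposition 9.

Apply it to the point $-v_r\otimes a_0$. We get at least $4(r/8)^N$ maps $f:\{0,\dots,N\}\to\{1,\dots,r\}$ with $f(0)=r$ that admit a relation
$$\sum_{i=0}^N t_i\,v_{f(i)}\otimes a_i=0,\qquad t_i\ge0,\quad t_0=1.$$

Up to scale, the only linear relation among the $v_j$ is $\sum v_j=0$. So the vectors $b_j=\sum_{f(i)=j}t_ia_i$ are all equal. They are nonzero because $T^{-1}b_r$ has positive last coordinate. Thus the fibres of $f$ form a Tverberg partition.

Each unordered partition arises from at most $(r-1)!$ maps, which proves the first inequality. The second follows from $(r-1)!\le(r/2)^{r-1}$. ∎

## 5. Proof of Theorem 3

By the limiting argument of Section 3, assume that the distributions are absolutely continuous. Take normalized lifts with respect to their average, and put $a_i=a(X_i)$. The matrices $M_i=\mathbb E\,a_ia_i^{\mathsf T}$ have trace 1 and sum $I$.

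Let $\Delta=|\det(a_1,\dots,a_D)|$. By independence and multilinearity, $\mathbb E\Delta^2$ is the coefficient in Fact C. Hence
$$\mathbb E\Delta^2\ge\rho:=D!/D^D\ge e^{-D}.\tag{5}$$

We reveal the $a_i$ in an adaptive order, choose factors $t_i\in(0,1]$, and keep the sum $S$ of the revealed vectors $t_ia_i$. We maintain $|S|^2\le D-j$, where $j$ is the number of unrevealed vectors.

Since $\sum M_i=I$, some unrevealed index satisfies $S^{\mathsf T}M_iS\le|S|^2/j$. Reveal the first such $a_i$, and put
$$s=|\langle S,a_i\rangle|,\qquad t_i=\big(s+\sqrt{1+s^2}\big)^{-1}.$$
Then $t_i^2+2st_i=1$, so $|S|^2$ increases by at most 1. Conditionally on the earlier steps,
$$\mathbb E\,t_i^{-2}\le4(1+\mathbb Es^2)\le4D/j.$$

Thus $\tau=\prod t_i$ satisfies $\mathbb E\tau^{-2}\le4^D/\rho$. Since $\Delta\le1$, Hölder's inequality gives
$$\rho\le\mathbb E\Delta^{2/3}\le(\mathbb E[\Delta\tau])^{2/3}(\mathbb E\tau^{-2})^{1/3}.$$
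Hence $\mathbb E[\Delta\tau]\ge2^{-D}\rho^2$.

For fixed $a_1,\dots,a_D$, with $\theta_i$ and $c$ as in Lemma 5, we have
$$\mathbb E_\theta\Big|\sum\theta_it_ia_i\Big|^2=c^2\Big|\sum t_ia_i\Big|^2+(1-c^2)\sum t_i^2\le D.$$
Apply (1) to the vectors $t_ia_i$ with $z=0$. By Jensen's inequality, $\operatorname{cone}(a_1,\dots,a_D)$ has standard Gaussian measure at least $2^{-D}\Delta\tau$.

By Fubini's theorem, some $y\ne0$ lies in this random cone with probability at least $4^{-D}\rho^2$. The corresponding point $x\in\mathbb R^d$ proves the theorem, since $4e^2<30$. ∎

## 6. Proof of Theorem 4

We need a matrix lemma in the spirit of Rump [24]. The use of cycles to study rainbow bases of maximal determinant also appears in [8].

**Lemma 10.** *Let $Q$ be a complex $l\times l$ matrix such that $\det(I-ZQ)\ne0$ for every complex diagonal $Z$ with entries of modulus at most 1. Then $|Q_{12}Q_{23}\cdots Q_{l1}|\le2^{l-1}$.*

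*Proof.* The hypothesis passes to principal submatrices, so $|Q_{ii}|<1$ for all $i$. This settles $l=1$.

For $l\ge2$, assume that the product is nonzero and put $b=Q_{ll}$. For $|z|=1$, define
$$Q'_{ij}(z)=Q_{ij}+\frac{zQ_{il}Q_{lj}}{1-zb}\qquad(i,j<l).$$
By the Schur complement formula, $Q'(z)$ satisfies the hypothesis. Induction gives $|Q'_{12}\cdots Q'_{l-1,1}|\le2^{l-2}$.

By Jensen's formula, the mean of $\log|Q'_{ij}(z)|$ over the unit circle is
$$\log\max\big(|Q_{ij}|,\ |Q_{il}Q_{lj}-bQ_{ij}|\big).$$
This is at least $\log|Q_{ij}|$, and also at least $\log(|Q_{il}Q_{lj}|/2)$. Average the logarithm of the inductive inequality. Using the second estimate for the last factor and the first estimate for the others gives the claim. ∎

**Proof of Theorem 4.** Assume $n\ge2$. By perturbing and passing to a limit, assume also that the $nD$ points are distinct and in general position.

Replace the points by their normalized lifts with respect to the uniform measure on their union. Let $\mu_i$ be the uniform measure on the lifted set $P_i$. Inequality (5) holds for independent samples from these measures. Put
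$$\delta=\frac1{20D^3},\qquad\eta=\frac{e^{-D}}{4D^4}\Big(1+\frac2\delta\Big)^{-D}.$$
Since $4D^4\le8^D$ and $8\cdot41e<1000$, we have $\eta\ge(10D)^{-3D}$.

*Step 1: discard points with light neighbourhoods.* Let $\mathbb B$ be the Euclidean unit ball. Starting from $S_i^0=P_i$, define
$$K_i^t=\operatorname{conv}\big(S_i^t\cup-S_i^t\cup e^{-D}\mathbb B\big),\qquad S_i^{t+1}=\{a\in S_i^t:\mu_i(a+\delta K_i^t)\ge\eta\}.$$

Take a maximal subset of $S_i^t\setminus S_i^{t+1}$ with pairwise distances greater than $\delta$ in the norm of $K_i^t$. By comparing volumes, it has at most $(1+2/\delta)^D$ points. The $\delta$-balls about these points cover $S_i^t\setminus S_i^{t+1}$, and each has measure less than $\eta$. So the first $2D^3$ rounds remove total measure at most $e^{-D}/2$, summed over all $i$.

Let $\Phi(K)$ be the largest absolute determinant of $D$ vectors in $K$. The product $\prod_i\Phi(K_i^t)$ lies in $[e^{-D^3},1]$, and each factor is nonincreasing in $t$. Hence some $t<2D^3$ satisfies $\Phi(K_i^t)\le2\Phi(K_i^{t+1})$ for all $i$.

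Fix this $t$, and write $S_i=S_i^{t+1}$ and $K_i=K_i^{t+1}$. By Cramer's rule, points of $K_i^t$ have coordinates of absolute value at most 2 in a basis attaining $\Phi(K_i)$. Therefore
$$K_i^t\subseteq2D\,K_i.\tag{6}$$

*Step 2: choose a basis of maximal determinant.* By (5) and the bound on the removed measure, some tuple in $\prod S_i$ has squared determinant at least $e^{-D}/2>e^{-2D}$.

The maximum of $|\det|$ over $\prod K_i$ is attained at points of the generating sets $S_i\cup-S_i\cup e^{-D}\mathbb B$. By Hadamard's inequality, none of these maximizing points lies in $e^{-D}\mathbb B$. After changing signs, we get a maximizing matrix $A=(a_1,\dots,a_D)$ with $a_i\in S_i$. Set
$$Y_i=P_i\cap(a_i+\delta K_i^t).$$
By the definition of $S_i$, we have $|Y_i|\ge\eta n$.

*Step 3: rescale the coordinates.* Put $R_{ji}=\max_{b\in K_i}|(A^{-1}b)_j|$. Let $C$ be any matrix whose $i$-th column lies in $A^{-1}K_i$ for each $i$. By the maximality of $A$, all principal minors of $C$ have absolute value at most 1. So, for $Z$ as in Lemma 10,
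$$\big|\det\big(I-\tfrac1{2D}ZC\big)-1\big|\le\big(1+\tfrac1{2D}\big)^D-1<1.$$

By Lemma 10, the product of the entries of $C$ along any simple cycle of length $l$ has absolute value at most $(4D)^l$. Such a cycle uses each column at most once, and the columns can be chosen independently. Hence the same bound holds for $R$.

Define
$$\lambda_j=\sup\ \prod_{h=1}^s\frac{R_{j_{h-1}j_h}}{4D},$$
where the supremum runs over all sequences $j=j_0,j_1,\dots,j_s$ with $s\ge0$. Deleting a cycle does not decrease the product, so $1\le\lambda_j<\infty$. By construction,
$$R_{ji}\lambda_i\le4D\lambda_j\qquad\text{for all }i,j.\tag{7}$$

*Step 4: find the common point.* Let $A'$ have its $i$-th column in $Y_i$ for each $i$, and write $A'=A(I+\Gamma)$. By (6), $|\Gamma_{ji}|\le2D\delta R_{ji}$. For the norm $\|v\|=\max_j|v_j|/\lambda_j$, inequality (7) gives
$$\|\Gamma\|\le8D^3\delta=2/5.$$
Hence $I+\Gamma$ is invertible and $\|(I+\Gamma)^{-1}\lambda-\lambda\|\le2/3$. In particular, $(I+\Gamma)^{-1}\lambda$ has positive coordinates.

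The nonzero vector $y=A\lambda=A'(I+\Gamma)^{-1}\lambda$ thus lies in the cone of the columns of every such $A'$. The corresponding point of $\mathbb R^d$ lies in every simplex with one vertex from each of the original sets corresponding to $Y_1,\dots,Y_D$. ∎
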